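\documentclass[11pt]{amsart}
\usepackage{times}
\usepackage{amsfonts}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{claim}{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\tp}{\operatorname{tp}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\dep}{\operatorname{dp}}
\newcommand{\nf}[1]{\mathrel{\downarrow_{#1}}}
\newcommand{\tv}{\subseteq_t}
\newcommand{\na}{\subseteq_{na}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\U}{\mathcal{U}}

\begin{document}

\title{Hulls and the Main Gap in Uncountable Languages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
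Shelah's Main Gap Theorem concerns theories in a countable language.
We prove a Main Gap for the class of all models of a complete
first-order theory $T$ of arbitrary cardinality, assuming that there is a
Vop\v{e}nka cardinal $\kappa>|T|$. Either, for some $\mu<\kappa$, the
theory has $2^\lambda$ models in every cardinality
$\lambda=\lambda^{\mu}\geq\kappa$, or each model is prime and minimal
over a well-founded independent tree of submodels of cardinality at most
$\kappa$. In the second case there are at most
$\beth_\gamma(|\alpha|+\kappa)$ models of cardinality $\aleph_\alpha$,
for a fixed $\gamma$. We work with locally atomic models, called hulls,
in place of prime models. The new dividing line asks whether two hulls of
an independent pair can be compared after further independent copies of
the two sides have been added. The large cardinal is used to find these
copies inside a given model.
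\end{abstract}

\maketitle

\section{Introduction}

Let $I(\lambda,T)$ be the number of models of $T$ of cardinality
$\lambda$, up to isomorphism. The Main Gap Theorem of
S.~Shelah~\cite{Sh:c} states that for a complete countable $T$, either
$I(\lambda,T)=2^\lambda$ for all uncountable $\lambda$, or every model is
prime over a well-founded tree of small submodels and
$I(\aleph_\alpha,T)<\beth_{\omega_1}(|\alpha|+\aleph_0)$. B.~Hart,
E.~Hrushovski and M.~C.~Laskowski later listed all the possible
spectra~\cite{HHL}. Morley's categoricity theorem was extended by Shelah
to uncountable languages half a century ago. The corresponding extension
of the Main Gap is a long-standing problem of Shelah (see~\cite{Sh:702}).

Structure theorems have been obtained for several other classes.
O.~Lessmann~\cite{Le} introduced a rank for finite diagrams, in a language
of any size. He used it to construct prime models and regular types for
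the $(D,\aleph_0)$-homogeneous models of a totally transcendental diagram
$D$, and the Main Gap for that class followed in joint work with
R.~Grossberg~\cite{GrLe}. It is also known for excellent
classes~\cite{GrHa}, for locally saturated submodels of a homogeneous
structure~\cite{HySh}, and for the $\aleph_\epsilon$-saturated models of a
superstable theory~\cite[X]{Sh:c}. In each case prime models over trees
are supplied by the hypotheses. They are not supplied in the most basic
case: the full diagram $D=D(T)$, whose models are all the models of~$T$.
For countable $T$, Shelah showed that either the prime models exist or an
order can be coded by omitting a type (see~\cite[XII]{Sh:c}, and
\cite{LaUl} for a recent treatment). That argument rests on the Omitting
Types Theorem, which fails in uncountable languages.

The closest earlier work is by Shelah and S.~Buechler~\cite{ShBu}. They
proved that a model of a superstable theory with NDOP, countable or not,
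is minimal over an independent tree of small submodels. Using stable
groups, they also showed that it is constructible over the tree for a
local notion of isolation. This does not bound the number of models,
since the tree need not determine the model. We address that point.

\begin{theorem}\label{main}
Let $\kappa$ be a Vop\v{e}nka cardinal and let $T$ be a complete
first-order theory with $|T|<\kappa$. One of the following holds.
\begin{enumerate}
\item There is $\mu<\kappa$ such that $I(\lambda,T)=2^\lambda$ for every
$\lambda\geq\kappa$ with $\lambda^\mu=\lambda$.
\item Every model of $T$ is prime and minimal over a well-founded
independent tree of elementary submodels of cardinality at most $\kappa$.
Moreover, there is $\gamma<(2^{|T|})^+$ such that
\[
I(\aleph_\alpha,T)\leq\beth_\gamma(|\alpha|+\kappa)
\qquad\text{for every ordinal $\alpha$.}
\]
\end{enumerate}
\end{theorem}

Thus, if there are arbitrarily large Vop\v{e}nka cardinals, the dichotomy
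holds for every first-order theory. The result is weaker than the
countable theorem in two respects. First, it uses a large cardinal, which
also appears in the bounds. Apart from inaccessibility, this hypothesis
enters only in Lemma~\ref{closed}, and we do not know whether it can be
removed. Second, (1) is asserted only when $\lambda^\mu=\lambda$.

Here is the idea. Suppose that an independent pair of models has two
different hulls. We take many copies of each side and code an order by
choosing one hull or the other over each pair of copies. The attempt may
fail, because the extra copies can make the two hulls indistinguishable.
If it always fails in this way, we say that hulls are \emph{stably
unique}. We then decompose a given model so that every small piece of the
tree is repeated many times. The extra copies can now be absorbed by the
model itself, as in the Eilenberg swindle for projective modules, and
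stable uniqueness becomes uniqueness.

The sections are as follows.
\begin{description}
\item[Section 2] We fix the notation and state the results that we quote.
\item[Section 3] Under NDOP, hulls of independent trees exist, are
minimal, and can be chosen freely in coherent systems.
\item[Section 4] We define stable uniqueness. Its failure for pairs gives
many models. If it holds for pairs, then it holds in all dimensions.
\item[Section 5] We construct decompositions with many repetitions.
\item[Section 6] We carry out the absorption argument, obtain prime
models, and count.
\end{description}

\section{The Context}

Let $T$ be complete, with infinite models. We work in a monster model of
$T^{eq}$. Models are elementary submodels of it, and embeddings are
elementary. We use the calculus of forking, orthogonality and regular
types as in \cite{Pi} and~\cite{Sh:c}. We write $A\nf{C}B$ for
independence and $R$ for the rank $R^\infty$. A set $B$ is
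\emph{dominated by $A$ over $M$} if $d\nf{M}A$ implies $d\nf{M}AB$ for
every~$d$.

A \emph{tree} is a nonempty set of finite sequences closed under initial
segments, and a \emph{subtree} is a subset which is a tree. The
predecessor of $\nu$ is $\nu^-$. An \emph{independent tree} is an
increasing family of models $(M_\eta)_{\eta\in I}$ such that
\[
M_\nu\nf{M_{\nu^-}}\bigcup\{M_\rho\mid\rho\not\geq\nu\}
\]
for every $\nu$ other than the root. We put
$M_J=\bigcup_{\eta\in J}M_\eta$. A family of models containing $M$ and
independent over $M$ is regarded as an independent tree with root~$M$.

\begin{definition}
\begin{enumerate}
\item We write $A\tv B$ if $A\subseteq B$ and every formula over $A$
satisfied by a tuple from $B$ is satisfied by a tuple from $A$.
\item A type $p\in S(A)$ is \emph{$\ell$-isolated} if for each
$\phi(x,y)$, some formula of $p$ implies the $\phi$-type of $p$. A set is
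\emph{$\ell$-atomic over $A$} if all its finite tuples have
$\ell$-isolated types over $A$.
\item A \emph{hull} of $A$ is a model which contains $A$ and is
$\ell$-atomic over $A$.
\end{enumerate}
\end{definition}

The following properties are standard, and we often use them without
mention.

\begin{lemma}\label{basic}
Let $T$ be stable.
\begin{enumerate}
\item If $M\subseteq A$ is a model and $B\nf{M}A$, then $A\tv AB$. In
particular, $M_J\tv M_I$ for each subtree $J$ of an independent tree.
\item If $p\in S(A)$ is $\ell$-isolated and $A\tv B$, then $p$ has a
unique extension to $B$, and it is $\ell$-isolated by the same formulas.
\item If $A\subseteq B\subseteq C$, $B$ is $\ell$-atomic over $A$ and $C$
is $\ell$-atomic over $B$, then $C$ is $\ell$-atomic over $A$.
\item Suppose that $C$ and the sets $A_k$ contain a model $M$, that $P_k$
is a hull of $A_k$, and that $C$ and the $P_k$ are independent over $M$.
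Then $C\cup\bigcup_kP_k$ is $\ell$-atomic over $C\cup\bigcup_kA_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) is finite satisfiability of nonforking extensions. For (2), the
statement that $\psi(x)$ does not decide $\phi(x,y)$ is a formula in $y$
over $A$. For (3), let $\psi(x,b)$ isolate the $\phi$-type of $c$ over
$B$. Choose $\chi(z)\in\tp(b/A)$ deciding all the formulas
$\forall x(\psi(x,z)\to\pm\phi(x,a))$ with $a\in A$, and use
$\exists z(\chi\wedge\psi)$. For (4), add the $P_k$ one at a time, using
(1)--(3).
\end{proof}

\begin{fact}[{\cite[VIII, X]{Sh:c}}]\label{many}
If $T$ is unsuperstable, or is superstable and has DOP or is deep, then
$I(\lambda,T)=2^\lambda$ for all $\lambda>2^{|T|}$.
\end{fact}

We may therefore assume the following until the proof of
Theorem~\ref{main}.

\begin{hypothesis}
$T$ is superstable, has NDOP, and is shallow.
\end{hypothesis}

A \emph{block over $M$} is a model containing $M$ which is dominated over
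$M$ by one of its elements $a$, where $\tp(a/M)$ is regular.

\begin{fact}[{\cite[X]{Sh:c}, see also \cite{HaMa}}]\label{ndop}
\begin{enumerate}
\item Let $\theta>2^{|T|}$ be regular and let $(M_\eta)_{\eta\in I}$ be an
independent tree of $\theta$-saturated models. The
$\aleph_\epsilon$-prime model $P$ over $M_I$ is $\theta$-saturated and is
dominated by $M_I$ over each $M_\eta$. Every nonalgebraic type over $P$ is
nonorthogonal to some $M_\eta$.
\item The depths $\dep(p)$ of regular types are bounded below
$(2^{|T|})^+$. If $B$ is a block over $M$, as witnessed by $a$, and
$q\in S(B)$ is regular and orthogonal to $M$, then
$\dep(q)<\dep(\tp(a/M))$.
\end{enumerate}
\end{fact}

Part (2) is usually stated for $\aleph_\epsilon$-saturated models. The
form above follows by passing to such a model containing $M$ and
independent from $B$ over $M$.

For models $M\subseteq N$, write $M\na N$ if every formula over $M$ with a
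solution in $N\setminus M$ has a solution in $M\setminus\acl(F)$, for each
finite $F\subseteq M$. The models $M\na N$ are closed under unions of
chains, and each $A\subseteq N$ lies in one of cardinality at most
$|A|+|T|$.

\begin{fact}[{\cite{ShBu}, see also \cite[\S8.3]{Pi}}]\label{na}
\begin{enumerate}
\item If $P\subsetneq N$ are models, then $\tp(c/P)$ is regular for some
$c\in N$.
\item If $M\na N$ and $M\subseteq A\subseteq N$, then there is $M'\na N$
containing $A$ and dominated by $A$ over $M$.
\item Let $M\subseteq P\subseteq N$ be models with $M\na N$. Let $c\in N$
be such that $\tp(c/P)$ is regular and nonorthogonal to $M$. Then there is
$c'\in N$ with $c'\nf{M}P$ such that $\tp(c'/P)$ is regular and
nonorthogonal to $\tp(c/P)$.
\end{enumerate}
\end{fact}

Call a nonempty definable set \emph{homogeneous} if some definable group
acts on it definably and transitively. The group and the action may use
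any parameters. We need the basic results on internality, binding groups
and generic types.

\begin{fact}[{\cite{Hr}, \cite[\S1.6, \S7.4]{Pi}}]\label{groups}
Let $B=\acl(B)$ and let $X$ be a $B$-definable set.
\begin{enumerate}
\item If $\tp(c/B)$ is nonorthogonal to a type concentrated on $X$, then
$\tp(c'/B)$ is $X$-internal for some $c'\in\dcl(Bc)\setminus B$.
\item If $q\in S(B)$ is $X$-internal, there is $n$ such that
$c_0\in\dcl(Bc_1\dots c_nX)$ whenever $c_0,\dots,c_n$ are independent
realizations of $q$.
\item If in addition the realizations of $q$ are independent from $X$ over
$B$, then each formula of $q$ is implied by a formula of $q$ which defines
a homogeneous set.
\item If $Y$ is homogeneous, the global types of rank $R(Y)$ in $Y$ are
generic. For each $\phi$ they have only finitely many $\phi$-types.
\end{enumerate}
\end{fact}

Part (3) combines the binding group theorem with the theorem that a
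type-definable homogeneous space in a stable theory is an intersection of
definable ones.

The next statement is a special case of Shelah's theorem on skeleton-like
sequences.

\begin{fact}[{\cite[Theorem 3.19]{Sh:E59}}]\label{skeleton}
Let $\mu$ be infinite and $\lambda>\mu^+$. Suppose that for each linear
order $L$ of cardinality $\lambda$ we are given a set $S_L$ of cardinality
$\lambda$, an asymmetric relation $\Psi$ on $S_L$, and elements
$a_s\in S_L$ for $s\in L$, such that:
\begin{enumerate}
\item $\Psi(a_s,a_t)$ holds if and only if $s<t$;
\item for each $b\in S_L$ there is $L_0\subseteq L$ with $|L_0|\leq\mu$
such that the truth values of $\Psi(a_s,b)$ and $\Psi(b,a_s)$ depend only
on the quantifier-free type of $s$ over~$L_0$.
\end{enumerate}
Then the structures $(S_L,\Psi)$ have $2^\lambda$ isomorphism types.
\end{fact}

\begin{fact}[{\cite[\S24]{Ka}, see also \cite{BT}}]\label{vopenka}
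A cardinal $\kappa$ is Vop\v{e}nka if and only if it is inaccessible and
for every $E\subseteq V_\kappa$ there is $\alpha<\kappa$ with the
following property. Whenever $\alpha<\beta<\kappa$, there are
$\zeta<\kappa$ and an elementary embedding
\[
j\colon(V_\beta,\in,E\cap V_\beta)\to(V_\zeta,\in,E\cap V_\zeta)
\]
with critical point $\alpha$ and $j(\alpha)>\beta$.
\end{fact}

\section{Hulls and Systems}

In a countable stable theory every set has a hull, because the formulas
$\phi$ can be treated one after another. In an uncountable language we
must treat them all at once, and homogeneous sets make this possible. The
idea of using groups here comes from \cite[\S6]{ShBu}. We need a relative
version, so we give the proof.

\subsection{Existence and minimality}

Let $(M_\eta)_{\eta\in I}$ be an independent tree inside a model $N$, and
let $A=M_I$. Fix a regular $\theta>2^{|T|}+|N|+|I|$. Let
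$(N^*,(M^*_\eta)_{\eta\in I})$ be a $\theta$-saturated elementary
extension of $N$ with predicates for the $M_\eta$, and let $A^*=M^*_I$.
Independence over a model is expressed by finite satisfiability, so
$(M^*_\eta)_{\eta\in I}$ is an independent tree. A formula over $N$
satisfied in $A^*$ is satisfied in $A$, and likewise for $M^*_\eta$ and
$M_\eta$. Let $P^*$ be $\aleph_\epsilon$-prime over $A^*$.

If $C\subseteq N$ is $\ell$-atomic over $A$, then $\tp(C/A)$ is realized
in $P^*$ and has a unique extension to $A^*$. After moving $P^*$ over
$A^*$, we may thus assume that $C\subseteq P^*$.

\begin{lemma}\label{internal}
Let $A^*\subseteq B=\acl(B)\subseteq P^*$ and $c\in P^*\setminus B$. There
are a $B$-definable set $X$ and $c'\in\dcl(Bc)\setminus B$ such that
$\tp(c'/B)$ is $X$-internal and $c\nf{B}X$.
\end{lemma}

\begin{proof}
Let $q=\tp(c/B)$. Among the stationary types nonorthogonal to $q$, choose
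$p$ of least rank $\beta$. Some regular type $r$ is nonorthogonal to both
$p$ and $q$. By Fact~\ref{ndop}(1), we may take $r$ to be a stationary
type over a finite subset of some $M^*_\eta$. Conjugating $p$ over this
finite set, we may assume that $p$ is also based on $M^*_\eta$. It is
still nonorthogonal to $r$, hence to $q$. Let $X$ be defined by a formula
of $p$ over $M^*_\eta$ of rank $\beta$. Fact~\ref{groups}(1) gives $c'$.

Let $d$ be a finite tuple from $X$. Choose a maximal sequence $d_0$ of
entries of $d$, each of rank $\beta$ over $B$ and its predecessors. Then
$d_0\nf{M^*_\eta}A^*$, so $d_0\nf{M^*_\eta}P^*$ by domination, and thus
$c\nf{B}d_0$. Every other entry of $d$ has rank less than $\beta$ over
$Bd_0$, and $q$ is orthogonal to all types of such rank. Adding these
entries one at a time gives $c\nf{B}d$.
\end{proof}

\begin{lemma}\label{reach}
Let $e\in P^*$ be finite and let $\phi(x,e)$ be consistent. There are a
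tuple $a\in A^*$ and $\chi(y,z)\in\tp(e,a)$ with the following property.
Suppose that $C=\acl(C)$, that $e',a'\in C$ satisfy $\chi$, and that $C$
meets every $C$-definable homogeneous set of rank at most
$R(\phi(x,e'))$. Then $\phi(x,e')$ has a solution in $C$.
\end{lemma}

\begin{proof}
Let $B=\acl(A^*e)$ and let $c\in P^*$ be a solution. We use induction on
$R(\tp(c/B))$. If $c\in B$, choose a formula $\psi(x,e,a)$ true of $c$
with finitely many solutions, say $n$. Let $\chi$ say that $\psi(x,y,z)$
has $n$ solutions, one of which satisfies $\phi(x,y)$.

Otherwise take $c'$ from Lemma~\ref{internal}, and write $c'=h(c)$ with
$h$ a $B$-definable function. The rank of $c$ over $Bc'$ is smaller.
Regarding $\phi(x,e)$ as a formula with parameters $ec'$, we obtain $a_1$
and $\chi_1(y,w,z_1)$ by induction. By Fact~\ref{groups}(3), there is a
set $Y_b$, defined with a parameter $b\in B$, such that
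\begin{itemize}
\item[$(*)$] $Y_b$ is homogeneous, it is contained in the image of
$\phi(x,e)$ under $h$, and all its elements satisfy $\chi_1(e,w,a_1)$.
\end{itemize}
We may assume that $b$ includes the parameters of $h$. Fix formulas for
the group and its action, and quantify existentially over their
parameters. Then $(*)$ is witnessed by a formula in $b,e,a_1$. Choose
$a\supseteq a_1$ in $A^*$ with $b\in\acl(ea)$. As in the first case, some
$\chi\in\tp(e,a)$ guarantees that $(*)$ holds for $b',e',a_1'$, for some
$b'\in\acl(e'a')$.

Now let $C,e',a'$ be as in the statement. The set $Y_{b'}$ is
$C$-definable, homogeneous, and of rank at most $R(\phi(x,e'))$. So it
contains some $w\in C$. Then $\chi_1(e',w,a_1')$ holds, and the induction
hypothesis applies.
\end{proof}

\begin{theorem}\label{hull}
Let $A=M_I$ be the union of an independent tree.
\begin{enumerate}
\item If $A\subseteq C\subseteq N$, where $N$ is a model and $C$ is
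$\ell$-atomic over $A$, then $N$ contains a hull of $C$.
\item A hull $P$ of $A$ has no proper elementary submodel containing $A$.
\item A hull $P$ of $A$ is a hull of every set between $A$ and $P$. It is
dominated by $A$ over each $M_\eta$, and $|P|\leq|A|+|T|$.
\item Every nonalgebraic type over a hull of $A$ is nonorthogonal to some
$M_\eta$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $C'\supseteq C$ be a maximal subset of $N$ which is $\ell$-atomic
over $C$. It contains every element of $N$ which is $\ell$-isolated over
it, so it is algebraically closed. Suppose that some consistent formula
$\phi(x,e)$ over $C'$ has no solution in $C'$, and choose one of least
rank $\alpha$.

Let $Y$ be a $C'$-definable homogeneous set with $R(Y)\leq\alpha$. If $Y$
has a nonempty $C'$-definable subset of rank less than $\alpha$, then $Y$
meets $C'$ by the choice of $\alpha$. If not, every type over $C'$ in $Y$
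has rank $R(Y)$. By Fact~\ref{groups}(4) all these types are
$\ell$-isolated, so again $Y$ meets $C'$.

Since $e$ is $\ell$-isolated over $A$, we may assume that $e\in P^*$. Take
$a$ and $\chi$ from Lemma~\ref{reach}. Some $a'\in A$ satisfies
$\chi(e,z)$, so $\phi(x,e)$ has a solution in $C'$, a contradiction. Hence
$C'$ is a model.

(2) Take $N=P$ and assume that $P\subseteq P^*$. Suppose that
$A\subseteq P'\subseteq P$, that $P'$ is a model, and that
$c\in P\setminus P'$. Let $B=\acl(A^*P')$. Since $P\nf{A}A^*$, we have
$c\nf{P'}B$ and $c\notin B$. Take $X$ and $c'=h(c)$ from
Lemma~\ref{internal}. By Fact~\ref{groups}(2),
$c'\in\dcl(Bc_1\dots c_nX)$, where $c,c_1,\dots,c_n$ are independent
realizations of $\tp(c/B)$. This is witnessed by a formula in
$c_1,\dots,c_n$ over $Bc$. The type of $c_1\dots c_n$ over $Bc$ does not
fork over $P'$, so that formula is satisfied in $P'$. Therefore
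$c'\in\dcl(BX)$. As $c'\nf{B}X$, we get $c'\in B$, a contradiction.

(3) The first assertion follows from (1) and (2). If $d\nf{M_\eta}A$, then
$A\tv Ad$, so $P\nf{A}d$. The bound follows from (2) and the
L\"owenheim--Skolem theorem.

(4) Again take $N=P\subseteq P^*$. By Fact~\ref{ndop}(1), the type is
nonorthogonal to some $M^*_\eta$. Since $P\nf{M_\eta}M^*_\eta$, it is
nonorthogonal to $M_\eta$.
\end{proof}

So if $C\supseteq A$ is $\ell$-atomic over $A$, the hulls of $C$ are
exactly the hulls of $A$ which contain~$C$.

\subsection{Systems}

Fix an independent tree $(M_\eta)_{\eta\in I}$. Let $\U$ be a nonempty set
of finite subtrees of $I$ which is closed under taking subtrees.

\begin{definition}
A \emph{system on $\U$} is a family $(N_u)_{u\in\U}$ such that $N_u$ is a
hull of $M_u$, and $N_u\subseteq N_v$ whenever $u\subseteq v$. It is
\emph{full} if $\U$ contains all finite subtrees. We put
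$\partial_v=M_v\cup\bigcup_{u\subsetneq v}N_u$.
\end{definition}

If $u$ is a chain with last node $\nu$, then $N_u=M_\nu$. The definition
makes no demand of independence on the $N_u$, because this turns out to be
automatic. The next lemma adapts the theory of stable systems
in~\cite[XII, \S2]{Sh:c}.

\begin{lemma}\label{system}
Let $(N_u)_{u\in\U}$ be a system and let $C=M_I\cup\bigcup_uN_u$.
\begin{enumerate}
\item $C$ is $\ell$-atomic over $M_I$.
\item A map on $C$ which is elementary on $M_I$ and on each $N_u$ is
elementary.
\item Let $J$ be a subtree, and suppose that finitely many tuples
$c_u\in N_u$ together satisfy a formula $\phi$. Then $\phi$ is satisfied
by tuples $c'_u\in N_{u\cap J}$ such that $c'_u=c_u$ whenever
$u\subseteq J$.
\item The system extends to a full system inside any model containing $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1)--(3) we may assume that $\U$ is finite and, by Lemma~\ref{basic},
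that $I=\bigcup\U$. We use induction on $|\U|$, the case $|\U|=1$ being
trivial. Let $v$ be maximal in $\U$. For (3) we may assume that $v$ can be
chosen with $v\not\subseteq J$. Put $\U'=\U\setminus\{v\}$ and
$C'=\bigcup_{u\in\U'}N_u$.

Suppose that $v$ is a chain with last node $\nu$. Then
$\bigcup\U'=I\setminus\{\nu\}$. The set $C'$ is $\ell$-atomic over
$M_{I\setminus\{\nu\}}\tv M_I$. This gives (1) and (2), and also
$M_\nu\nf{M_{\nu^-}}C'$. So in (3) we can replace $c_v$ by a tuple from
$M_{\nu^-}$ and apply the induction hypothesis.

Suppose that $v$ is not a chain, so that $\bigcup\U'=I$. By (3) for $\U'$
and the subtree $v$, we have $\partial_v\tv C'$. By Theorem~\ref{hull}(3),
$N_v$ is $\ell$-atomic over $\partial_v$. This gives (1) and (2). For (3),
choose $\psi(x,b)\in\tp(c_v/\partial_v)$ implying
$\phi(x,(c_u)_{u\in\U'})$. Apply the induction hypothesis to the formula
$\exists x\,\psi\wedge\forall x(\psi\to\phi)$. It moves $b$ to a tuple
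$b'$ in the model $N_{v\cap J}$, and we take for $c'_v$ a solution of
$\psi(x,b')$ in that model.

For (4), choose the missing $N_v$ by induction on $|v|$. By (1),
$\partial_v$ is $\ell$-atomic over $M_v$, so Theorem~\ref{hull}(1) applies
in any model containing $\partial_v$.
\end{proof}

Given a full system and any subtree $J$, let
$N_J=\bigcup_{u\subseteq J}N_u$. This is a hull of $M_J$, and
Lemma~\ref{system}(3) gives
\begin{equation}\label{indep}
N_J\nf{N_{J\cap K}}N_K
\qquad\text{for all subtrees $J,K$.}
\end{equation}
By minimality, a full system chosen inside a hull $N$ of $M_I$ has
$N_I=N$.

\begin{definition}
Let $[n]=\{1,\dots,n\}$, with $n\geq2$. An \emph{$n$-cube} is a full
system $(M_w)_{w\subseteq[n]}$ on a family of $n$ models $M_{\{i\}}$
independent over $M_\emptyset$. We call $M_\emptyset$ its \emph{base}, the
$M_{\{i\}}$ its \emph{vertices}, $M_{[n]}$ its \emph{top}, and
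$\bigcup_{w\neq[n]}M_w$ its \emph{boundary}.

A \emph{cube of subtrees} is a family of subtrees $(J_w)_{w\subseteq[n]}$
with $J_w\cap J_{w'}=J_{w\cap w'}$ and $J_w\cup J_{w'}=J_{w\cup w'}$.
\end{definition}

By \eqref{indep} and Theorem~\ref{hull}(3), a cube of subtrees gives a
cube $(N_{J_w})_{w\subseteq[n]}$.

\section{Stable Uniqueness}

\begin{definition}
Let $M$ be a model and let $\X$ be a set of models containing $M$. A
\emph{copy} is a model isomorphic over $M$ to a member of $\X$. An
\emph{$\X$-enlargement} of a model $N\supseteq M$ is a hull of
$N\cup\bigcup_kX_k$, where the $X_k$ are copies, and $N$ and the $X_k$ are
independent over $M$. An \emph{$\X$-model} is an $\X$-enlargement of $M$.
\end{definition}

\begin{lemma}\label{enlarge}
\begin{enumerate}
\item An enlargement of an enlargement of $N$ is an enlargement of $N$, by
the union of the two families of copies. The same holds for continuous
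chains.
\item If $M\subseteq N_0\subseteq N$, every enlargement of $N_0$ embeds
over $N_0$ in an enlargement of $N$.
\item If $Q$ is a hull of an independent family of copies and
$P\subseteq Q$ is a hull of a subfamily, then $Q$ is an enlargement
of~$P$.
\item Let $M\subseteq M'\subseteq N$ and let $\X'$ consist of
$\X$-enlargements of $M'$. Then every $\X'$-enlargement of $N$, taken over
the base $M'$, is an $\X$-enlargement of $N$.
\item A subset $C$ of an enlargement of $N$ lies in an enlargement of $N$
by at most $|C|+\aleph_0$ copies.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) and (4) follow from Lemma~\ref{basic}, and (3) from
Theorem~\ref{hull}(3). For (2), move the enlargement over $N_0$ so that
the union $X$ of its copies is independent from $N$ over $M$. Then
$N_0X\tv NX$, and Theorem~\ref{hull}(1) applies. For (5), choose a full
system in the enlargement.
\end{proof}

\begin{definition}
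A cube is \emph{stably unique} if every hull of its boundary embeds, over
the boundary, in an enlargement of its top by copies of its vertices over
its base.
\end{definition}

\subsection{Many models}

\begin{theorem}\label{nonstructure}
Let $\mu\geq|T|$. If some $2$-cube of cardinality at most $\mu$ is not
stably unique, then $I(\lambda,T)=2^\lambda$ whenever
$\lambda=\lambda^\mu>\mu^+$.
\end{theorem}

\begin{proof}
Let the cube have base $M$, vertices $\X=\{X_0,X_1\}$ and top $P$. Let
$P'$ be a hull of $X_0\cup X_1$ which embeds over $X_0\cup X_1$ in no
enlargement of $P$. By minimality, neither vertex is equal to $M$.

For a linear order $L$, take independent copies $X_i^s$ of $X_i$, for
$(s,i)\in L\times2$. The \emph{pattern} of a finite $u\subseteq L\times2$
is its type under maps which preserve the order of the first coordinates
and fix the second. There is exactly one such map between two sets with
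the same pattern. We choose a full system on the $X^s_i$, by induction on
$|u|$ and for all $L$ at once, so that these maps induce compatible
isomorphisms of the $N_u$. To do so, choose $N_u$ for one set of each
pattern and transport it along the induced map on $\partial_u$, which is
elementary by Lemma~\ref{system}(2). For $u=\{(s,0),(t,1)\}$ we use $P'$
if $s<t$, and $P$ if $s\geq t$.

Let $N_L$ be the union of the system. An automorphism of $L$ induces one
of $N_L$. If $L\subseteq L'$, then $N_{L'}$ is an enlargement of $N_L$.

Let $|L|=\lambda$, so that $|N_L|=\lambda$. Let $S_L$ be the set of
elementary maps $X_0\cup X_1\to N_L$. It has cardinality $\lambda$, and it
contains the natural maps $a_s$ onto $X^s_0\cup X^s_1$. For $b,c\in S_L$,
let $\Phi(b,c)$ say that $b$ and $c$ agree on $M$, and that
\[
g=(b\restriction X_0)\cup(c\restriction X_1)
\]
extends to an embedding of $P'$ into an enlargement of $N_L$ by copies of
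$g(X_0)$ and $g(X_1)$ over $g(M)$. Let $\Psi(b,c)$ be
$\Phi(b,c)\wedge\neg\Phi(c,b)$. The isomorphism type of $(S_L,\Psi)$
depends only on that of $N_L$, so it suffices to check the hypotheses of
Fact~\ref{skeleton}.

If $s<t$, then $\Phi(a_s,a_t)$ holds by construction. If $s\geq t$, it
fails, since $N_L$ is an enlargement of the copy of $P$ placed over
$X^s_0\cup X^t_1$.

Now let $b\in S_L$. Its range lies in $N_{L_0}$ for some $L_0$ with
$|L_0|\leq\mu$. If $b$ is not the identity on $M$, then $\Phi(a_s,b)$ and
$\Phi(b,a_s)$ are always false. Otherwise they refer to
$\X$-enlargements, so by Lemma~\ref{enlarge}(1,2) their truth values do
not change when $L$ is extended. If $s$ and $t$ have the same
quantifier-free type over $L_0$, some extension of $L$ has an automorphism
fixing $L_0$ pointwise and sending $s$ to $t$. So the truth values for $s$
and $t$ agree.
\end{proof}

\subsection{Higher dimensions}

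From now on, $\kappa>|T|$ is inaccessible and \emph{small} means of
cardinality less than $\kappa$.

\begin{remark}\label{extend}
Suppose that all small $n$-cubes are stably unique. Let $h$ be an
elementary map from the boundary of a small $n$-cube into a small model
$G$. Then $h$ extends to an embedding of the top into an enlargement of
$G$, by at most $|G|+|T|$ copies of the images of the vertices over the
image of the base. Indeed, $G$ contains a hull of the range of $h$. Apply
stable uniqueness to the cube with this top, and then
Lemma~\ref{enlarge}(2,5).
\end{remark}

The next lemma is a first instance of absorption.

\begin{lemma}\label{universal}
Suppose that all small $2$-cubes are stably unique. Let $\X$ be finite,
and let $\chi<\kappa$ be regular and larger than $|T|$ and the
cardinalities of the members of $\X$. Let $Q$ be an $\X$-model with
$|Q|\leq\chi$, and let $U$ be an enlargement of $Q$ by $\chi$ copies of
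each member of $\X$. Then every enlargement $Q'$ of $Q$ by at most $\chi$
copies embeds in $U$ over $Q$.
\end{lemma}

\begin{proof}
Let $X_k$, for $k\in K$, be the copies used in $U$, and fix a full system
in $U$. For $S\subseteq K$, let $U_S$ be the resulting hull of
$Q\cup\bigcup_{k\in S}X_k$. We build continuous increasing sequences
$G_\alpha$, $S_\alpha$, $f_\alpha$ for $\alpha\leq\chi$. Each $G_\alpha$
is an enlargement of $Q$ by a specified family of at most $\chi$ copies,
and these families increase. The map
$f_\alpha\colon U_{S_\alpha}\to G_\alpha$ is an embedding over $Q$ which
sends each $X_k$ with $k\in S_\alpha$ onto a specified copy. We start with
$G_0=Q'$ and $S_0=\emptyset$.

At a successor step we take $k\notin S_\alpha$ and a specified copy $Y$,
not yet used, of the same member of $\X$. By stationarity, the union of
$f_\alpha$ with an isomorphism $X_k\to Y$ over $M$ is elementary. It is
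defined on the boundary of the $2$-cube with vertices $U_{S_\alpha}$ and
$X_k$ and top $U_{S_\alpha\cup\{k\}}$. Both vertices are $\X$-models. By
Remark~\ref{extend} and Lemma~\ref{enlarge}(4), the map extends to an
embedding of the top into an $\X$-enlargement $G_{\alpha+1}$ of
$G_\alpha$.

At such a step we can prescribe $Y$, since $|S_\alpha|<\chi$. We can
instead prescribe $k$, after enlarging $G_\alpha$ by a new copy. So we can
arrange that all of $K$ and all the specified copies are eventually used.
Then $f_\chi(U)$ contains $Q$ and all the specified copies. By minimality,
$f_\chi(U)=G_\chi\supseteq Q'$.
\end{proof}

\begin{theorem}\label{cubes}
If all small $2$-cubes are stably unique, then so are all small $n$-cubes,
for every $n\geq2$.
\end{theorem}

\begin{proof}
Assume the result for $n$. Let $(M_w)$ be a small $(n+1)$-cube, indexed by
the subsets of $\{0\}\cup[n]$, with boundary $\partial$ and top $P$. Let
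$P'$ be another hull of $\partial$. Let $\X$ be the set of vertices, and
put $F=M_{[n]}$, $\mu=|P|+|T|$ and $\chi=(2^\mu)^+$.

Let $K$ be a set of cardinality $\chi$ disjoint from $[n]$. Choose
automorphisms $g_k$ over $F$, for $k\in K$, such that the models
$Y_k=g_k(M_{\{0\}})$ are independent over $F$. Together with the
$M_{\{i\}}$ for $i\in[n]$, they form an independent family over
$M_\emptyset$, indexed by $[n]\cup K$. For $w\subsetneq[n]$, put $N_w=M_w$
and $N_{w\cup\{k\}}=g_k(M_{w\cup\{0\}})$. Extend this to a system on all
the sets $w\cup s$, where $w\subsetneq[n]$ and $s\subseteq K$ is finite.
Let $Q_w=\bigcup_sN_{w\cup s}$ and
$\partial'=\bigcup_{w\subsetneq[n]}Q_w$.

For each $S\subseteq K$, extend this system by
\[
N_{[n]}=F,\qquad
N_{[n]\cup\{k\}}=
\begin{cases}
g_k(P')&\text{if $k\in S$,}\\
g_k(P)&\text{if $k\notin S$,}
\end{cases}
\]
and then to a full system, with union $Q^S$. Each $Q^S$ is the top of an
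$n$-cube with faces $Q_w$ and boundary $\partial'$. By the induction
hypothesis and Lemma~\ref{enlarge}(3--5), $Q^S$ embeds over $\partial'$ in
an $\X$-enlargement of $Q=Q^\emptyset$ by at most $\chi$ copies. Let $U$
be as in Lemma~\ref{universal}. We obtain embeddings $h_S\colon Q^S\to U$
over $\partial'$.

There are at most $\chi^\mu=\chi$ maps from $F$ to $U$. So there are
$S,S'$ with $h_S\restriction F=h_{S'}\restriction F$, and with some
$k\in S\setminus S'$. The embeddings $h_Sg_k\colon P'\to U$ and
$h_{S'}g_k\colon P\to U$ agree on $\partial$, because
$g_k(\partial)\subseteq F\cup\partial'$. The image of $P$ is a hull of
$Y_k\cup\bigcup_{i\in[n]}M_{\{i\}}$, so $U$ is an enlargement of it by
Lemma~\ref{enlarge}(3). Hence $P'$ embeds over $\partial$ in an
enlargement of $P$.
\end{proof}

\section{Decompositions with Repetitions}

Assume now that $\kappa$ is Vop\v{e}nka. Call a small model $M\subseteq N$
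\emph{closed in $N$} if for every small model $B$ with
$M\subsetneq B\subseteq N$, there are $\kappa$ copies of $B$ over $M$ in
$N$ which are independent over $M$.

\begin{lemma}\label{closed}
Every small subset of a model $N$ is contained in a small $M\na N$ which
is closed in $N$.
\end{lemma}

\begin{proof}
Suppose not. Build a continuous increasing chain of small models
$M_\xi\na N$, for $\xi<\kappa$, containing the given set. At stage $\xi$,
let $B_\xi$ witness that $M_\xi$ is not closed. A maximal independent
family of copies of $B_\xi$ over $M_\xi$ in $N$ is small, and we put one
inside $M_{\xi+1}$.

Up to isomorphism, the language and each of these models belong to
$V_\kappa$. Let $E=\{(\xi,M_\xi,B_\xi)\mid\xi<\kappa\}$, and take $\alpha$
from Fact~\ref{vopenka}. Choose a limit ordinal $\beta<\kappa$ such that
$V_\beta$ contains the triples with $\xi\leq\alpha$, and take the
corresponding $j$.

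For $\xi<\alpha$ we have $j(M_\xi)=M_\xi$. Since $j$ moves every ordinal
in $[\alpha,\beta)$, this implies that $M_\xi\in V_\alpha$. So $j$ fixes
the language and $M_\alpha$ pointwise, and it restricts to an embedding of
$B_\alpha$ into $B_{j(\alpha)}\subseteq N$ over $M_\alpha$.

For $b\in B_\alpha$, the type $\tp(b/M_\alpha)$ is definable over
$M_\alpha$. Applying $j$, we see that $\tp(j(b)/M_{j(\alpha)})$ has the
same definitions. Hence
\[
j[B_\alpha]\nf{M_\alpha}M_{j(\alpha)}.
\]
As $M_{\alpha+1}\subseteq M_{j(\alpha)}$, this contradicts the maximality
of the family chosen at stage $\alpha$.
\end{proof}

The following lemma is the basic step in the decomposition
of~\cite{ShBu}.

\begin{lemma}\label{step}
Let $M\na N$, and let an independent family of blocks over $M$ be given in
$N$. Then $N$ is a hull of an independent family of blocks over $M$,
obtained by extending the given blocks and adding new ones.
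\end{lemma}

\begin{proof}
Extend the family to a maximal one, with dominating elements $a_i$. Extend
the $i$th block to a maximal subset $A_i$ of $N$ dominated by $a_i$ over
$M$. The $A_i$ are independent over $M$, and $A_i\na N$ by
Fact~\ref{na}(2). Let $P\subseteq N$ be a hull of $M\cup\bigcup_iA_i$.
Suppose that $P\neq N$, and take a regular type $p$ over $P$ realized
in~$N$.

If $p$ is nonorthogonal to $M$, then Fact~\ref{na}(3,2) gives a block in
$N$ independent from $P$ over $M$. This contradicts the maximality of the
family. Otherwise $p$ is nonorthogonal to some $A_i$, by
Theorem~\ref{hull}(4). Then Fact~\ref{na}(3) gives $c\in N\setminus A_i$
such that $\tp(c/A_i)$ is orthogonal to $M$. But then $A_ic$ is dominated
by $a_i$ over $M$, which contradicts the maximality of $A_i$.
\end{proof}

Call a subtree $L$ a \emph{cone at $\nu$} if $\nu\in L$ and every node of
$L$ is comparable with $\nu$.

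\begin{theorem}\label{decomposition}
There is $\gamma_0<(2^{|T|})^+$ such that every model $N$ is a hull of an
independent tree $(M_\eta)_{\eta\in I}$ of small models, where $I$ is
well-founded of rank at most $\gamma_0$ and $|I|\leq|N|$. Moreover, there
are a full system $(N_u)$ in $N$ and, for each $\eta$, a set $D_\eta$ of
at most $\kappa$ immediate successors of $\eta$, such that:
\begin{itemize}
\item[$(\dagger)$] if $\nu$ is not the root and $L$ is a small cone at
$\nu$, then $N_L$ embeds in $M_\rho$ over $M_{\nu^-}$ for $\kappa$ many
$\rho\in D_{\nu^-}$.
\end{itemize}
\end{theorem}

\begin{proof}
We choose, level by level, models $M_\eta\na A_\eta\subseteq N$ with
$M_\eta$ small and closed in $A_\eta$. At the root, $A_\eta=N$ and we use
Lemma~\ref{closed}.

Suppose that $M_\eta$ and $A_\eta$ are given. Up to isomorphism over
$M_\eta$, there are at most $\kappa$ small blocks over $M_\eta$ in
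$A_\eta$. Each has $\kappa$ independent copies in $A_\eta$, and any small
set is independent over $M_\eta$ from one of these copies. So in $\kappa$
steps we can choose one independent family in $A_\eta$ which includes
$\kappa$ copies of each small block. Apply Lemma~\ref{step} to this
family. Let the resulting blocks be the models $A_\nu$ with $\nu^-=\eta$,
and let $a_\nu$ be their dominating elements. Let $D_\eta$ index the
blocks which extend the chosen copies. By Lemma~\ref{closed}, choose
$M_\nu$ so as to contain $M_\eta$, $a_\nu$ and, if $\nu\in D_\eta$, the
chosen copy. By transitivity of independence, the $M_\eta$ form an
independent tree. The $a_\nu$ are distinct, so $|I|\leq|N|$.

Let $\rho^-=\nu$ and $\nu^-=\eta$. Then $\tp(a_\rho/M_\nu)$ is orthogonal
to $M_\eta$. Otherwise, as $M_\eta\na A_\nu$, Fact~\ref{na}(3) would give
an element of $A_\nu\setminus M_\eta$ independent from $a_\nu$ over
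$M_\eta$, contrary to domination. So Fact~\ref{ndop}(2) bounds the rank
of~$I$. By induction on the rank and Lemma~\ref{basic}(3,4), $A_\eta$ is a
hull of $\bigcup_{\rho\geq\eta}M_\rho$. In particular, $N$ is a hull of
$M_I$.

Choose the system by induction on $|u|$. If $u$ is not a chain, let $\nu$
be the highest node at which $u$ is a cone. Inductively
$\partial_u\subseteq A_\nu$, and we choose $N_u\subseteq A_\nu$. Then for
every small cone $L$ at $\nu$, we have
$M_\nu\subseteq N_L\subseteq A_\nu$. So $N_L$ is a small block over
$M_{\nu^-}$ in $A_{\nu^-}$, and $(\dagger)$ follows.
\end{proof}

\section{Applications}

In this section $\kappa$ is Vop\v{e}nka. Until the final proof we assume
that all small $2$-cubes are stably unique, so that Remark~\ref{extend}
applies in every dimension. Fix a model $N$ and the data of
Theorem~\ref{decomposition}. Call a subtree $J$ \emph{rich} if
$D_\eta\subseteq J$ for all $\eta\in J$.

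\subsection{Prime models}

\begin{theorem}\label{absorb}
Let $(J_w)_{w\subseteq[n]}$ be a cube of subtrees, with $n\geq2$. Suppose
that $J=J_{[n]}$ is rich and $|J|\leq\kappa$. Then every hull $P'$ of
$\partial=\bigcup_{w\neq[n]}N_{J_w}$ is isomorphic to $N_J$ over
$\partial$.
\end{theorem}

\begin{proof}
If $J$ consists of the root, there is nothing to prove. Otherwise
$|J|=\kappa$ by $(\dagger)$. Choose a second full system $(N'_u)$ on $J$
inside $P'$, with $N'_u=N_u$ whenever $u\subseteq J_w$ for some
$w\neq[n]$. By minimality, $N'_J=P'$. We shall map $N_J$ and $N'_J$ onto a
common model. The copies introduced along the way are recorded as extra
leaves, and each is later absorbed into the image of a node of $J$.

A \emph{position} consists of a small subtree $K\subseteq J$, an
elementary map $g$ on $M_K$, a small family of small models $X_z$, called
\emph{spare leaves}, and a model $G$, such that:
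\begin{itemize}
\item[(a)] each $X_z$ contains $g(M_{\eta_z})$ for a specified
$\eta_z\in K$;
\item[(b)] the tree $(g(M_\eta))_{\eta\in K}$, with each $X_z$ attached as
a new successor of $\eta_z$, is independent, and $G$ is a hull of it;
\item[(c)] for each $z$ there are $\kappa$ many $\rho\in D_{\eta_z}$ such
that the inverse of $g\restriction M_{\eta_z}$ extends to an embedding of
$X_z$ into $M_\rho$.
\end{itemize}

\begin{claim}
Let a position be given, and let $(H_v)_{v\subseteq[m]}$ be a cube of
subtrees of $K$, with $m\geq2$. Let $(N^\circ_u)$ be one of the two
systems. If it is the second, assume that each
$H_{\{i\}}\setminus H_\emptyset$ is contained in some $J_{\{j\}}$. Let $h$
be an elementary map from the boundary of $(N^\circ_{H_v})$ into $G$ which
agrees with $g$. Then $h$ extends to an embedding of $N^\circ_{H_{[m]}}$
into the model of a position obtained by adding spare leaves and extending
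$G$.
\end{claim}

To prove the Claim, let $O=h(N^\circ_{H_\emptyset})$. By
Remark~\ref{extend}, $h$ extends to an embedding into a small enlargement
$G'$ of $G$ by copies $Y$ of the models $h(N^\circ_{H_{\{i\}}})$ over $O$.

For each minimal node $\nu$ of $H_{\{i\}}\setminus H_\emptyset$, let
$L_\nu$ be the set of nodes of $H_{\{i\}}$ comparable with $\nu$. This is
a small cone at $\nu$, and $N^\circ_{L_\nu}=N_{L_\nu}$ by our assumption.
In each copy $Y$, declare the image of $N_{L_\nu}$ to be a spare leaf
attached at $\nu^-$. Condition (c) holds by $(\dagger)$.

By \eqref{indep}, such a leaf is independent, over $g(M_{\nu^-})$, from
$O$ together with the other leaves in $Y$. Also $Y$ is independent, over
$O$, from $G$ together with the other copies. So the extended tree is
independent. By Theorem~\ref{hull}(3), $Y$ is a hull of $O$ and its own
leaves. By Lemma~\ref{basic}, $G'$ is therefore a hull of $G$ and the new
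leaves, and hence of the extended tree. This proves the Claim.

\smallskip
We build a sequence of positions of length $\kappa$, in which $K$, $g$ and
$G$ increase continuously. Write $K_w=K\cap J_w$. Along with the positions
we build increasing embeddings
\[
f\colon N_K\to G,\qquad f'\colon N'_K\to G,
\]
which extend $g$ and agree on $N_{K_w}$ for all $w\neq[n]$. We start with
the root, the identity maps, and no spare leaves.

At a successor step we add one node $\rho\in J\setminus K$ with
$\rho^-\in K$. There are two kinds of step. In the first, $\rho$ is any
prescribed such node, and we put $X=g(M_{\rho^-})$. In the second, a spare
leaf $X=X_z$ is prescribed and is removed from the list. We then choose
$\rho\in D_{\eta_z}\setminus K$ as in (c); it lies in $J$ because $J$ is
rich.

In both cases, extend $g\restriction M_{\rho^-}$ to $M_\rho$ so that
\[
X\subseteq g(M_\rho)\qquad\text{and}\qquad g(M_\rho)\nf{X}G.
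\]
Let $K^+=K\cup\{\rho\}$. The new tree is independent, so $g$ is elementary
on $M_{K^+}$ by stationarity. The union of the old tree is $\tv$ in the
union of the new one. So $G$ extends to a hull of the new tree, and we
have a position.

It remains to extend $f$ and $f'$. Let $w_0$ be the least $w$ with
$\rho\in J_w$. It has at most one element. First apply the Claim to the
$2$-cube whose vertices are $K_{w_0}$ and the chain of initial segments of
$\rho$. This defines $f$ on $N_{K^+_{w_0}}$. Next define $f$ on
$N_{K^+_w}$ for $w\supsetneq w_0$, by induction on $|w|$. For this, apply
the Claim to the cube with base $K_{w_0}$ and vertices
\[
K^+_{w_0}\qquad\text{and}\qquad K_{w_0\cup\{i\}}\quad(i\in w\setminus w_0).
\]
Its top is $K^+_w$. Its maximal proper faces are $K_w$ and the
$K^+_{w\setminus\{i\}}$ for $i\in w\setminus w_0$, on which $f$ is already
defined. These partial maps are compatible by \eqref{indep}, and their
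union is elementary by Lemma~\ref{system}(2).

For $w=[n]$, apply the Claim once more, to the second system. This time
use $f'$ on $N'_K$ and $f$ on the other faces. The additional assumption
of the Claim holds for this cube. The extended maps $f$ and $f'$ agree on
$N_{K^+_w}$ for all $w\neq[n]$, as required.

At a limit stage we take unions, and we keep the spare leaves which have
not been removed. The resulting tree is independent by finite character.
The unions of the trees form a $\tv$-increasing chain, so the union of the
models $G$ is a hull of the resulting tree.

Each step creates fewer than $\kappa$ spare leaves, and $\kappa$ is
regular. We can thus arrange that every node of $J$ is added and every
spare leaf is removed at some stage. After $\kappa$ steps, $G$ is a hull
of $g(M_J)$. By minimality, $f(N_J)=G=f'(P')$. Since $f$ and $f'$ agree on
$\partial$, the map $f^{-1}f'$ is the required isomorphism.
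\end{proof}

\begin{corollary}\label{prime}
$N$ is prime and minimal over an independent tree of submodels of
cardinality at most $\kappa$. This tree has rank at most $\gamma_0$ and at
most $|N|$ nodes.
\end{corollary}

\begin{proof}
Let $\hat I=I\setminus\bigcup_\eta D_\eta$, a tree under the induced
order. For $\nu\in I$, let $\pi(\nu)$ be the longest initial segment of
$\nu$ in $\hat I$. Each fibre of $\pi$ has cardinality at most $\kappa$.
For a finite subtree $s$ of $\hat I$, the set $\pi^{-1}(s)$ is a rich
subtree of $I$ of cardinality at most $\kappa$. Put
$\hat N_s=N_{\pi^{-1}(s)}$, and put $\hat M_\eta=\hat N_s$ when $s$ is the
chain with last node $\eta$. By \eqref{indep} and Theorem~\ref{hull}(3),
$(\hat M_\eta)_{\eta\in\hat I}$ is an independent tree and $(\hat N_s)$ is
a full system on it with union $N$. In particular, $N$ is minimal over
this tree.

Let $h$ be an elementary map from $\bigcup_\eta\hat M_\eta$ into a model
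$N'$. We extend $h$ to $\hat N_s$ by induction on $|s|$. If $s$ is a
chain, there is nothing to do. Otherwise $s$ has $n\geq2$ maximal nodes,
and the subtrees obtained by deleting some of them give a cube with top
$\hat N_s$. The map $h$ is already defined on its boundary, and it is
elementary there by Lemma~\ref{system}(2). The model $N'$ contains a hull
of the image of the boundary. By Theorem~\ref{absorb}, $h$ extends to an
isomorphism of $\hat N_s$ onto that hull. The union of these maps embeds
$N$ in $N'$.
\end{proof}

\subsection{The number of models}

\begin{proof}[Proof of Theorem~\ref{main}]
By Fact~\ref{many} and Theorem~\ref{nonstructure}, (1) holds unless $T$ is
superstable, has NDOP, is shallow, and all small $2$-cubes are stably
unique. In that case Corollary~\ref{prime} gives the first assertion
of~(2).

An isomorphism of two independent trees is an isomorphism of the index
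trees together with compatible isomorphisms of the models. The union of
the latter is elementary, by stationarity. So two models which are prime
and minimal over isomorphic trees are isomorphic, and it suffices to count
the trees.

Let $\chi=|\alpha|+2^\kappa$. Consider independent trees with at most
$\aleph_\alpha$ nodes, whose models have cardinality at most $\kappa$. We
show by induction on $\beta$ that, up to isomorphism over a given root
$M$, at most $\beth_{\beta+1}(\chi)$ of them have rank at most $\beta$.

There are at most $2^\kappa$ possibilities over $M$ for the model at an
immediate successor of the root. By the induction hypothesis, there are
then at most $\beth_\beta(\chi)$ possibilities for the whole tree above
that successor. The tree is determined by the number of successors of each
kind, and each of these numbers has at most $|\alpha|+\aleph_0$ possible
values. This gives at most
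\[
(|\alpha|+\aleph_0)^{\beth_\beta(\chi)}=\beth_{\beta+1}(\chi)
\]
trees. Finally, there are at most $2^\kappa$ roots, so
\[
I(\aleph_\alpha,T)\leq\beth_{\gamma_0+1}(\chi)
\leq\beth_{\gamma_0+2}(|\alpha|+\kappa).\qedhere
\]
\end{proof}

\end{document}
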